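\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gap}{gap}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{The Structure of All Level Sets in\\ Two-Dimensional Gradient Fields}
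\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the level sets of the two-dimensional Ginzburg--Landau ($\nabla\phi$) field with a uniformly convex potential, a class of models which includes the discrete Gaussian free field. We find the asymptotic size and spatial distribution of the level set at every height whose distance from the order of the maximum diverges, however slowly. One formula, in terms of Gaussian multiplicative chaos, covers the extreme levels, the intermediate levels and all scales in between. At the extreme end it confirms the growth law conjectured for the free field by Cortines, Hartung and Louidor, and shows that this law does not require Gaussianity. We also find the sharp right tail of the gap between the two highest values, answering a question of Ding and Zeitouni. The proofs rest on a strong approximation theorem: the Ginzburg--Landau field can be coupled with a discrete Gaussian free field so that their difference at each site is of order one, with all exponential moments bounded uniformly in the size of the box.
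\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Results}
\subsection{Introduction}
This paper is about the set of sites at which a two-dimensional random interface reaches a given height. Fix an even function $V\in C^2(\R)$ with $V(0)=0$, such that for some $0<c_-\le c_+<\infty$, $C<\infty$ and $\eta\in(0,1]$,
\begin{equation}\label{e:V}
c_-\le V''(t)\le c_+\,,\qquad |V''(t)-V''(s)|\le C|t-s|^\eta\,,\qquad s,t\in\R\,.
\end{equation}
Let $D:=(0,1)^2$ and $\Lambda_N:=ND\cap\Z^2$. The \emph{Ginzburg--Landau field} $\phi_N$ vanishes outside $\Lambda_N$, and on $\Lambda_N$ it has a density proportional to
\[
\exp\Big(-\sum_{\{x,y\}:\,x\sim y}V\big(\phi(x)-\phi(y)\big)\Big)\,.
\]
When $V$ is quadratic this is the discrete Gaussian free field (DGFF). For general $V$ the field is Gaussian only in the scaling limit: its macroscopic averages converge to those of $\sqrt g\,X$, where $g=g(V)>0$ and $X$ is the continuum Gaussian free field in $D$, with covariance $-\log|x-y|+O(1)$ in the bulk \cite{NS,GOS,Miller}. Schweiger, Wu and Zeitouni \cite{SWZ} showed, for Lipschitz $V''$, that $\max\phi_N-\sqrt g\,m_N$ is tight, where
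\[
m_N:=2\log N-\tfrac34\log\log N\,.
\]
It is therefore natural to index the level sets by their depth $v$ below $m_N$:
\begin{equation}
\Gamma_N(v):=\big\{x\in\Lambda_N:\ \phi_N(x)\ge\sqrt g\,(m_N-v)\big\}\,.
\end{equation}

For the DGFF, precise asymptotics are known at two scales. Biskup and Louidor \cite{BLint} treated the \emph{intermediate} level sets, where $v$ is proportional to $\log N$. Biskup, Gufler and Louidor \cite{BGL} treated the \emph{near-extreme} values, where $v$ is of order $\sqrt{\log N}$. For the \emph{extreme} level sets, where $N\to\infty$ first and $v\to\infty$ afterwards, Ding and Zeitouni \cite{DZ} showed that $|\Gamma_N(v)|$ grows exponentially in $v$. The exact growth in this regime was found for branching Brownian motion by Cortines, Hartung and Louidor \cite{CHL}: it is an exponential times a linear factor. They conjectured that the same law holds for the DGFF and for other models with scale-free correlations. For non-quadratic $V$, the only previous result on the size of high level sets that we know of is the exponent of the intermediate ones, due to Belius and Wu \cite{BW}.

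To describe the limits we recall Gaussian multiplicative chaos. Let $\cW$ be a white noise on $(0,\infty)\times\R^2$, let $p^D_t$ be the kernel of $\e^{t\Delta}$ in $D$ with zero boundary conditions, and set
\begin{equation}\label{e:Xeps}
X_\varepsilon(x):=\sqrt{4\pi}\int_\varepsilon^\infty\!\!\int_D p^D_t(x,y)\,\cW(\dd t,\dd y)\,,\qquad \sigma_\varepsilon^2(x):=\Var X_\varepsilon(x)\,.
\end{equation}
Then $X_\varepsilon\to X$ as $\varepsilon\to0$. The limits
\begin{equation}\label{e:GMC}
M_\gamma:=\lim_{\varepsilon\to0}\e^{\gamma X_\varepsilon-\gamma^2\sigma^2_\varepsilon/2}\,\dd x\quad(0\le\gamma<2)\,,\qquad
M':=\lim_{\varepsilon\to0}(2\sigma_\varepsilon^2-X_\varepsilon)\,\e^{2X_\varepsilon-2\sigma^2_\varepsilon}\,\dd x
\end{equation}
exist vaguely on $D$ in probability, and are almost surely non-zero positive measures. Moreover, $\sqrt{\log(1/\varepsilon)}\,\e^{2X_\varepsilon-2\sigma_\varepsilon^2}\dd x$ converges in the same sense to a multiple of $M'$. See \cite{Ber} for $\gamma<2$ and \cite{DRSV,Powell} for the critical case. With $\rad(x)$ the conformal radius of $D$ seen from $x$, we put
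\begin{equation}
Z_\gamma(\dd x):=\frac{\rad(x)^{\gamma^2/2}}{2-\gamma}\,M_\gamma(\dd x)\quad(0\le\gamma<2)\,,\qquad Z_2(\dd x):=2\rad(x)^2M'(\dd x)\,.
\end{equation}
These measures are almost surely finite. The normalization makes $Z_\gamma$ continuous at $\gamma=2$ \cite{APS}, although we will not use this.

\subsection{Results}
Throughout, $V$ is any potential satisfying \eqref{e:V}. Constants $C,c$ may depend on $V$ and may change from line to line. All fields $\phi_N$ are realized on the probability space of $\cW$, by the construction in Theorem~\ref{t:coupling} below. Limits in probability thus imply limits in law, jointly with the convergence of $\phi_N$ to $\sqrt g\,X$.

\subsubsection{Level Sets}
For $1\le v\le m_N$ define
\begin{equation}\label{e:KN}
K_N(v):=\frac{v}{\log N}\,\frac{N^2}{\sqrt{2\pi\log N}}\,\exp\Big(-\frac{(m_N-v)^2}{2\log N}\Big)\,.
\end{equation}
Our main result says that this is the density of sites at depth $v$, for every diverging $v$.

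\begin{thm}\label{t:main}
There is a function $c_V:[0,2]\to(0,\infty)$ with the following property. Let $v_N\le m_N$ be any sequence tending to infinity, set $u_N:=m_N-v_N$ and suppose that $u_N/\log N\to\gamma\in[0,2]$. Then
\begin{equation}\label{e:main}
\frac1{K_N(v_N)}\sum_{x\in\Lambda_N}\delta_{x/N}\otimes\delta_{\phi_N(x)/\sqrt g-u_N}\ \overset{\bP}{\longrightarrow}\ c_V(\gamma)\,Z_\gamma(\dd x)\otimes\e^{-\gamma s}\dd s
\end{equation}
vaguely on $\overline D\times\R$. If $\gamma>0$, the convergence holds on $\overline D\times(\R\cup\{+\infty\})$, and in particular
\[
\frac{|\Gamma_N(v_N)|}{K_N(v_N)}\ \overset{\bP}{\longrightarrow}\ \frac{c_V(\gamma)}{\gamma}\,Z_\gamma(D)\,.
\]
For the DGFF, $c_V(\gamma)=\e^{c_0\gamma^2/2}$, where $c_0$ is Euler's constant plus $\frac12\log8$.
\end{thm}

The convergence of $u_N/\log N$ can always be arranged along a subsequence, and negative heights are covered by symmetry. The theorem therefore describes the whole histogram of the field, apart from a bounded window at each end. The potential enters only through $g$ and the factor $c_V$. For the DGFF, the case $0<\gamma<2$ is due to \cite{BLint}, and \cite{BGL} contains an integrated form of the case $v_N\asymp\sqrt{\log N}$.

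At the extreme end we obtain the growth law conjectured in \cite[Subsection~1.4]{CHL}.

\begin{cor}\label{c:extreme}
Let $Z:=Z_2(D)$ and $C_\star:=c_V(2)/\sqrt{8\pi}$. For all $\epsilon>0$,
\begin{equation}\label{e:extreme}
\lim_{v\to\infty}\limsup_{N\to\infty}\ \bP\bigg(\Big|\frac{|\Gamma_N(v)|}{C_\star Z\,v\,\e^{2v}}-1\Big|>\epsilon\bigg)=0\,.
\end{equation}
Moreover, $\max\phi_N-\sqrt g\,m_N$ is tight.
\end{cor}

The last assertion recovers the theorem of \cite{SWZ}, under a weaker assumption on $V$ and by a different method.

Next, let $\gap_N$ be the difference between the largest and the second largest values of $\phi_N$ in $\Lambda_N$. For branching Brownian motion the analogous gap has an exponential tail, and its decay for the DGFF is posed as a problem in \cite{CHL}. Ding and Zeitouni \cite[Theorem~1.3]{DZ} proved Gaussian upper and lower bounds for the DGFF with different constants in the exponent, and asked for a precise estimate.

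\begin{thm}\label{t:gap}
There are $C<\infty$ and numbers $G_N\le C$ with $\liminf_N G_N>0$, such that for all $w\ge1$,
\[
\limsup_{N\to\infty}\Big|V'(w)^4\,\e^{4V(w)}\,\bP(\gap_N>w)-G_N\Big|\le \frac Cw\,.
\]
For the DGFF the sequence $G_N$ converges. In the usual normalization $V(t)=t^2/8$, the tail is thus asymptotic to a constant times $w^{-4}\e^{-w^2/2}$, as $N\to\infty$ followed by $w\to\infty$.
\end{thm}

\subsubsection{Gaussian Approximation}
The central limit theorem for $\phi_N$ concerns averages over many sites, and says nothing about the rare sites that form a high level set. What makes the results above possible is an approximation at single sites. Let $\Delta f(x):=\sum_{y\sim x}(f(y)-f(x))$, and let $\Delta_N$ be this operator in $\Lambda_N$ with zero boundary conditions.

\begin{thm}\label{t:coupling}
There is $g=g(V)>0$ such that one can construct from $\cW$, for every $N$, the field $\phi_N$ and a centered Gaussian field $h_N$ with covariance $2\pi g(-\Delta_N)^{-1}$, so that
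\begin{equation}\label{e:coupling}
\sup_{N}\ \max_{x\in\Lambda_N}\ \E\,\e^{\beta|\phi_N(x)-h_N(x)|}<\infty\qquad\text{for all }\beta>0\,.
\end{equation}
Moreover, $N^{-2}\sum_x\psi(x/N)\phi_N(x)\to\sqrt g\,\langle X,\psi\rangle$ in $L^2$ for all $\psi\in C_c(D)$.
\end{thm}

In the bulk both fields have variance of order $\log N$. By \eqref{e:coupling}, all but a bounded part of these fluctuations is exactly Gaussian. Proposition~\ref{p:increments} below gives more: the part of $\phi_N-h_N$ which is created at spatial scale $L$ is of order $L^{-\delta}$.

\subsection{Proof Outline}
\subsubsection{Gaussian Approximation}
We build $\phi_N$ and $h_N$ by running their Langevin dynamics from the distant past with the same noise. The derivative of $\phi_N(x)$ with respect to the noise is a heat kernel in the random environment $V''(\nabla\phi)$, while that of $h_N(x)$ is an ordinary heat kernel. By the Gaussian Poincar\'e inequality, the two fields are close if the two kernels are.

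We compare the kernels without constructing correctors. A shift of the noise of unit Cameron--Martin norm changes $\nabla\phi$ little on average, by an energy estimate. Together with Nash's H\"older estimate, this shows that the kernel at time $\tau$ changes by a relative amount $\tau^{-\delta}$. By Gaussian concentration the kernel is then nearly deterministic. A long product of nearly deterministic, symmetric kernels is nearly Gaussian. All errors are small in every $L^q$, which is essential because we later condition on very unlikely events.

\subsubsection{Level Sets}
The coupling writes $\phi_N$ as a Gaussian field made of the scales above $2^k$, plus an independent non-Gaussian field made of the scales below $2^k$, plus an error. At a given site, the probability that the error at scale $2^j$ is not small decays faster than any exponential in $j$. Conditioning the site to lie in a level set inflates this probability by at most $\e^{Cj}$. The error can therefore be ignored.

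We then compute two moments of the level set size, conditionally on the macroscopic scales and under a barrier. Given its endpoints, the distance from the field to the barrier is a Brownian bridge of duration about $\log N$, from a point $a$ determined by the macroscopic field to about $v$. It stays positive with probability about $1-\e^{-2av/\log N}$. When $v\asymp\log N$ this factor tends to one as $a\to\infty$, and we find subcritical chaos. When $v=o(\log N)$ it is about $2av/\log N$. The factor $a$ produces the critical chaos, and the factor $v$ is the linear prefactor in \eqref{e:extreme}.

\subsubsection{Distance to the Second Maximum}
Raising the maximum by $w$ maps all configurations bijectively onto those with a gap larger than $w$. The cost in energy is at least $4V(w)$. It is of this size, up to a constant, only when the four neighbors of the maximizer were within $O(1/V'(w))$ of the maximum. Our level set bounds show that this has probability of order $V'(w)^{-4}$.

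\subsection{Context, Extensions and Open Problems}
For branching Brownian motion, the growth law of \cite{CHL} has since been refined to include fluctuations \cite{MRR}, almost sure convergence \cite{HLW} and depths which diverge with time \cite{Flath}. For the DGFF, the maximum and the extremal process converge by \cite{BDZ,BLfull}. These works rely on exact branching or on exact Gaussian decompositions, and the Ginzburg--Landau field has neither. Earlier work on its extremes \cite{BW,SWZ} replaces them by Miller's harmonic coupling \cite{Miller}, and \cite{SWZ} also uses the quantitative homogenization results of \cite{AW,Wu}. We use none of these inputs.

Several ideas in the proofs come from elsewhere. Coupling Langevin dynamics through their noise goes back to Funaki and Spohn \cite{FS}, and the role of the environment $V''(\nabla\phi)$ to \cite{NS,GOS}. Armstrong and Dario \cite{AD} combined concentration in the noise with Nash's estimates to quantify the hydrodynamic limit. The principle that a function of Gaussian variables with a nearly constant gradient is nearly Gaussian underlies the second order Poincar\'e inequalities of Chatterjee \cite{Cha}. Bauerschmidt and Hofstetter \cite{BH} studied the maximum of the sine-Gordon field through a coupling with the free field, built by a different method. The barrier method is Bramson's \cite{Bra}, and conditioning a truncated second moment on the coarse field is standard in the theory of multiplicative chaos; see \cite{Ber,BLint,BGL}.

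We work in a square so that boundary conditions can be handled by reflection. We expect the results to hold in general domains and with a tilt, but do not prove this. We also leave open the second conjecture of \cite{CHL}, that the heights of the local maxima whose clusters carry $\Gamma_N(v)$ are asymptotically uniform. Finally, uniform convexity is used throughout, and it would be interesting to know what remains of \eqref{e:coupling} for potentials such as $V(t)=|t|$.

\subsection*{Organization of the Paper}
Section~\ref{s:tools} collects estimates on heat kernels, Langevin dynamics and Brownian bridges. Section~\ref{s:reduction} constructs the coupling and proves Theorem~\ref{t:coupling}. Section~\ref{s:moments} contains the moment computations, from which the remaining results are derived in Section~\ref{s:proofs}.

\section{Technical Tools}\label{s:tools}
We write $Y=O_*(b)$ if for every $q<\infty$ we have $(\E|Y|^q)^{1/q}\le C_qb$, with $C_q$ independent of all sites, times, scales and domains involved. For a function $u$ on $\Z^2$, $\nabla u(e)$ is its increment along the edge $e$, and $\|\cdot\|_p$ is the $\ell^p$ norm.

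\subsection{Heat Kernel Estimates}
An \emph{environment} is a function $a(t,e)\in[c_-,c_+]$ of time and of an unoriented edge of $\Z^2$, continuous in time. Solutions of
\begin{equation}\label{e:linear}
\partial_tu_t(x)=\sum_{y\sim x}a(t,xy)\big(u_t(y)-u_t(x)\big)
\end{equation}
are given by $u_t(x)=\sum_yP_{s,t}(x,y)u_s(y)$, where the kernel $P_{s,t}$ is doubly stochastic. Its transpose $P^*_{s,t}$ is the kernel of the time-reversed environment, so it obeys the same estimates. We use the upper bound and the continuity estimate of Nash, in the discrete form of \cite[Appendix~B]{GOS}. There are $C,c>0$ and $\vartheta\in(0,1/2)$, depending only on $c_\pm$, such that with $L:=1\vee\sqrt{t-s}$,
\begin{equation}\label{e:Nash}
P_{s,t}(x,y)\le CL^{-2}\e^{-c|x-y|/L}\,,\qquad \sum_y\big|P_{s,t}(x,y)-P_{s,t}(x',y)\big|\le C\Big(\frac{|x-x'|}L\Big)^{2\vartheta}.
\end{equation}

\begin{lem}\label{l:holder}
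Let $u_t=P_{s,t}u_s$ and $L=1\vee\sqrt{t-s}$.
\begin{enumerate}
\item[(a)] $|P_{s,t}(x,y)-P_{s,t}(x',y')|\le CL^{-2-\vartheta}(|x-x'|+|y-y'|)^\vartheta$.
\item[(b)] If the environment and $u_s$ are random and $u_s(y)=O_*(b)$ for all $y$, then $u_t(x)-u_t(x')=O_*\big(b\,(|x-x'|/L)^\vartheta\big)$.
\item[(c)] If $u_s$ is $b$-Lipschitz and $L'\ge L\vee|x-x'|$, then $|u_t(x)-u_t(x')|\le CbL'(|x-x'|/L')^\vartheta$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), split $[s,t]$ at its midpoint and apply one bound in \eqref{e:Nash} to each half. Next, by the Cauchy--Schwarz inequality,
\begin{equation}\label{e:CS}
|u_t(x)-u_t(x')|^2\le C\Big(\frac{|x-x'|}L\Big)^{2\vartheta}\sum_y\big(P_{s,t}(x,y)+P_{s,t}(x',y)\big)u_s(y)^2\,.
\end{equation}
Replacing the kernels by their deterministic upper bound gives (b). In (c) we may assume $u_s(x)=0$. If $|x-x'|\ge L$, the first bound in \eqref{e:Nash} gives $Cb|x-x'|$. Otherwise \eqref{e:CS} gives $CbL^{1-\vartheta}|x-x'|^\vartheta$.
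\end{proof}

Fix a smooth $\rho\ge0$ supported in the unit disc, with $\rho(0)>0$. For $\ell\ge1$, let $\rho^\ell_x$ be the multiple of $\rho((\cdot-x)/\ell)$ whose sum over $\Z^2$ is one. Its derivatives of order $j\le3$ are $O(\ell^{-2-j})$. If $P,P'$ are the kernels of two environments $a,a'$, and $q_r:=P^*_{r,t}\rho_x^\ell$, $u_r:=P'_{s,r}\rho^\ell_y$, then differentiating $\langle q_r,u_r\rangle$ gives
\begin{equation}\label{e:Duhamel}
\big\langle\rho^\ell_x,(P'_{s,t}-P_{s,t})\rho^\ell_y\big\rangle=\int_s^t\sum_e(a-a')(r,e)\,\nabla q_r(e)\nabla u_r(e)\,\dd r\,.
\end{equation}
Differentiating $\|q_r\|_2^2$ and $\|u_r\|_2^2$ gives the energy bound
\begin{equation}\label{e:energy}
\int_s^t\big(\|\nabla q_r\|_2^2+\|\nabla u_r\|_2^2\big)\dd r\le C\ell^{-2}\,.
\end{equation}

We also consider \eqref{e:linear} in a set $U\subseteq\Z^2$ with zero boundary conditions. The corresponding kernel satisfies $0\le P^U_{s,t}\le P_{s,t}$. If $U=\Lambda_N$, we extend the solution by odd reflection and the environment by even reflection in the lines $\{x_i\in N\Z\}$, $i=1,2$. The extension solves \eqref{e:linear} on all of $\Z^2$, so Lemma~\ref{l:holder} applies to it.

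\subsection{Langevin Dynamics}
Let $(B_t(x):t\in\R)$, $x\in\Z^2$, be independent two-sided Brownian motions. By the noise in a time interval we mean their increments there. For $U\subseteq\Z^2$, let $(\phi^U_{s,t})_{t\ge s}$ be the solution of
\begin{equation}\label{e:Langevin}
\dd\phi_t(x)=\sum_{y\sim x}V'\big(\phi_t(y)-\phi_t(x)\big)\dd t+\sqrt2\,\dd B_t(x)\,,\qquad x\in U\,,
\end{equation}
which vanishes at time $s$ and outside $U$. Since $V'$ is Lipschitz, it is constructed pathwise by Picard iteration, in a polynomially weighted $\ell^2$ space. It is centered because $V$ is even. As $t-s\to\infty$, the law of $\phi^{\Lambda_N}_{s,t}$ tends to that of $\phi_N$. The difference of two solutions $\phi,\phi'$ of \eqref{e:Langevin} solves \eqref{e:linear} in the environment $\int_0^1V''(\nabla\phi+\theta\nabla(\phi'-\phi))\dd\theta$.

For a function $F$ of the noise, let $F^f$ be its value after $\dd B_t$ is replaced by $\dd B_t+f_t\dd t$, and set $\|f\|^2:=\int\|f_t\|_2^2\,\dd t$. We need the following standard Gaussian inequalities \cite{Bog,Pisier}.
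\begin{enumerate}
\item[(G1)] If $|F^f-F|\le b\|f\|^\eta$ for all $f$, then $F-\E F=O_*(b)$. This follows from the Gaussian isoperimetric inequality.
\item[(G2)] If $|F^f-F|\le b\|f\|$ for all $f$, then $\E\e^{\beta(F-\E F)}\le\e^{\beta^2b^2/2}$. If in addition the gradient $\mathsf DF$ of $f\mapsto F^f$ at $f=0$ satisfies $\|\mathsf DF\|=O_*(b')$, then $F-\E F=O_*(b')$.
\end{enumerate}

Under the shift $f$, the change in $\phi^U_{s,t}$ solves \eqref{e:linear} in $U$ with source $\sqrt2f$. Since $\|P^U_{r,t}(x,\cdot)\|_2^2\le C/(1\vee(t-r))$ in any environment, (G2) gives
\begin{equation}\label{e:subgauss}
\E\,\e^{\beta\phi^U_{s,t}(x)}\le(2+t-s)^{C\beta^2}\quad(\beta\in\R)\,,\qquad \phi^U_{s,t}(x)=O_*\big(\sqrt{\log(2+t-s)}\big)\,.
\end{equation}
Letting the shift tend to zero, we find for finitely supported $\psi$ that
\begin{equation}\label{e:derivative}
\big(\mathsf D\langle\psi,\phi^U_{s,t}\rangle\big)_r=\sqrt2\,(P^U_{r,t})^*\psi\,,\qquad s\le r\le t\,,
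\end{equation}
where the kernel is that of the environment $V''(\nabla\phi^U_{s,\cdot})$.

Finally we compare different domains and starting times. For $s\le s'\le r$, the function $w_r:=(\phi^U_{s,r}-\phi^{\Z^2}_{s',r})1_U$ solves \eqref{e:linear} away from $U^c$, in some environment with kernel $\widehat P$. Hence
\begin{equation}\label{e:local}
w_r=\widehat P_{s',r}\,\phi^U_{s,s'}+\int_{s'}^r\widehat P_{r',r}F_{r'}\,\dd r'\,,
\end{equation}
where the source $F_{r'}(z)$ vanishes if $\dist(z,U^c)>1$ and is $O_*(\sqrt{\log(2+r'-s)})$ otherwise. With $s'=s$, \eqref{e:Nash} shows that for fixed $s,t$,
\begin{equation}\label{e:local2}
\E\big(\phi^U_{s,t}(x)-\phi^{\Z^2}_{s,t}(x)\big)^2\to0\qquad\text{as }\dist(x,U^c)\to\infty\,.
\end{equation}

\subsection{Random Walk Estimates}
Estimates of the next kind go back to Bramson \cite{Bra}; see also \cite[Subsection~2.1]{CHL}. We include a proof because we need uniformity over all large endpoints.

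\begin{lem}\label{l:ballot}
Fix $A\ge1$. Let $W$ be a Brownian bridge from $a$ to $b$ on $[0,T]$, let $0=s_0<\dots<s_m=T$ have spacings in $[1/A,A]$, and set $F(t):=A\log(2+t\wedge(T-t))$. Then
\begin{equation}\label{e:ballot1}
\bP\big(W_{s_j}\ge-F(s_j)\text{ for all }j\big)\le C_A\frac{(1+a^+)(1+b^+)}T\,.
\end{equation}
Moreover, for either choice of sign, as $a\wedge b\to\infty$ and uniformly in $T$ and $(s_j)$,
\begin{equation}\label{e:ballot2}
\bP\big(W_{s_j}\ge\pm F(s_j)\text{ for all }j\big)=(1+o(1))\big(1-\e^{-2ab/T}\big)\,.
\end{equation}
\end{lem}
\begin{proof}
Assume first that $a,b\ge1$. Then $p:=\bP(\min W>0)=1-\e^{-2ab/T}\asymp1\wedge(ab/T)$. Write $d=t\wedge(T-t)$ and let $\varphi_t$ be the density of $W_t$. The variance of $W_t$ lies in $[d/2,d]$, and its mean $\bar m$ satisfies $\bar m\ge a\wedge b$ and $\bar m^2\ge2abd/T$. Since $(\bar m-z)^2\ge\bar m^2/2-(z^+)^2$, it follows that
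\begin{equation}\label{e:dagger}
\frac{ab}{t(T-t)}\,\varphi_t(z)\le Cp\,d^{-3/2}\exp\Big(-\frac{(a\wedge b)^2}{8d}+\frac{(z^+)^2}{2d}\Big)\,.
\end{equation}
For $t=s_j$ with $0<j<m$, conditioning on $W_t$ gives
\[
\bP\big(\min W>0,\ W_t<F(t)\big)\le\int_0^{F(t)}\frac{2az}t\,\frac{2bz}{T-t}\,\varphi_t(z)\,\dd z\le Cp\,F(t)^3d^{-3/2}\e^{-(a\wedge b)^2/(8d)}\,.
\]
The sum over $j$ is $o(p)$, which proves the lower bound in \eqref{e:ballot2}.

For the upper bounds, the time and the value of the minimum of $W$ have joint density $\frac{2(a+y)(b+y)}{t(T-t)}\varphi_t(-y)$ at $(t,-y)$; see \cite[Section~2.8]{KS}. Therefore by \eqref{e:dagger},
\begin{equation}\label{e:contbarrier}
\bP\big(W\ge-2F\text{ on }[0,T]\big)\le p+Cp\int_0^TF(t)^3d^{-3/2}\e^{-(a\wedge b)^2/(8d)}\,\dd t\,.
\end{equation}
The integral is bounded, and it tends to zero as $a\wedge b\to\infty$.

Now condition on values $W_{s_j}\ge-F(s_j)$. The pieces of $W$ between the times $s_j$ are independent bridges of duration at most $A$, and $F$ is concave. A union bound over the pieces shows that $W\ge-y-2F$ on $[0,T]$ with conditional probability at least $1-C\e^{-cy^2}$. So the left side of \eqref{e:ballot1} is at most $(1-C\e^{-cy^2})^{-1}$ times the probability in \eqref{e:contbarrier}, taken with endpoints $a^++y$ and $b^++y$. A large constant $y$ gives \eqref{e:ballot1}, and $y=\sqrt{a\wedge b}$ gives the upper bound in \eqref{e:ballot2}.
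\end{proof}

\subsection{Uniform Tail Estimate for Gaussian Maxima}
\begin{lem}[Acosta {\cite[Theorem~1.1]{Acosta}}]\label{l:Acosta}
Let $\epsilon\in(0,1]$, $t:=\log(1/\epsilon)$, and let $Y$ be a centered continuous Gaussian field on $[0,1]^2$ with
\[
\big|\Cov(Y_x,Y_y)+\log(\epsilon\vee|x-y|)\big|\le C_0\,,\qquad\E(Y_x-Y_y)^2\le C_0|x-y|/\epsilon\,.
\]
Then $\bP(\max Y>2t-\frac34\log^+t+z)\le C\e^{-cz}$ for all $z\ge0$, where $C,c$ depend only on $C_0$.
\end{lem}
The reference treats small $\epsilon$. For $\epsilon$ bounded below, the claim follows from Dudley's bound and Gaussian concentration.

\section{Reduction to a Gaussian Field}\label{s:reduction}
In this section $\Lambda$ is either $\Lambda_N$ or $\Z^2$. The exponent $\delta>0$ depends only on $V$, and is decreased finitely many times. All claims are trivial at bounded scales, so we assume that the scales are large.

\subsection{The Heat Kernel of the Dynamics}
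Given $\tau$, set $L:=\sqrt\tau$ and $R_\tau:=L\log^2L$. Let $P_{0,\tau}$ be the kernel of the environment $V''(\nabla\phi^{\Z^2}_{0,\cdot})$, and define
\[
Q_\tau(x-y):=\E P_{0,\tau}(x,y)\,.
\]
This is a probability distribution on $\Z^2$. It is invariant under lattice rotations and reflections, and obeys the first bound in \eqref{e:Nash}.

\begin{lem}\label{l:conc}
For all $x,y$ we have $P_{0,\tau}(x,y)-Q_\tau(x-y)=O_*(\tau^{-1-\delta})$.
\end{lem}
\begin{proof}
Let $\epsilon:=\vartheta\eta/5$, $\ell:=L^{1-\epsilon}$ and $F:=\langle\rho_x^\ell,P_{0,\tau}\rho_y^\ell\rangle$. By Lemma~\ref{l:holder}(a), $|F-P_{0,\tau}(x,y)|\le CL^{-2-\epsilon\vartheta}$. It thus suffices to show that $F$ is concentrated.

Shift the noise by $f$, and let $w$ be the resulting change in $\phi^{\Z^2}_{0,\cdot}$. It solves \eqref{e:linear} with source $\sqrt2f$, so
\[
\tfrac12\partial_t\|w_t\|_2^2+c_-\|\nabla w_t\|_2^2\le\sqrt2\,\|f_t\|_2\|w_t\|_2\,.
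\]
Hence $\|w_t\|_2\le\sqrt2L\|f\|$ for $t\le\tau$, and $\int_0^\tau\|\nabla w_t\|_2^2\,\dd t\le CL^2\|f\|^2$.

By \eqref{e:V}, the environments before and after the shift differ by at most $C|\nabla w|^\eta$. In \eqref{e:Duhamel} we have $|\nabla u|\le C\ell^{-3}L^{1-\vartheta}$, by Lemma~\ref{l:holder}(c). Use this bound on a factor $|\nabla u|^\eta$, and apply H\"older's inequality to the remaining product $|\nabla w|^\eta|\nabla q||\nabla u|^{1-\eta}$. With \eqref{e:energy} we get
\[
|F^f-F|\le C\big(\ell^{-3}L^{1-\vartheta}\big)^\eta\,(L\|f\|)^\eta\,\ell^{-1}\,\ell^{-(1-\eta)}\le CL^{-2+4\epsilon-\vartheta\eta}\|f\|^\eta=CL^{-2-\epsilon}\|f\|^\eta\,.
\]
Now apply (G1).
\end{proof}

The same deterministic kernel appears for other starting times, and away from a boundary.

\begin{lem}\label{l:kernel}
Let $0\le s'-s\le\tau^2$, and let $P$ be the kernel on $\Z^2$ of the environment $V''(\nabla\phi^\Lambda_{s,\cdot})$, extended by reflection if $\Lambda=\Lambda_N$. If $\dist(x,\Lambda^c)\ge3R_\tau$, then
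\[
\sum_y\big|P_{s',s'+\tau}(y,x)-Q_\tau(y-x)\big|=O_*(\tau^{-\delta})\,.
\]
\end{lem}
\begin{proof}
We may take $s'=0$. Let $P'$ be the kernel of $V''(\nabla\phi^{\Z^2}_{0,\cdot})$. By \eqref{e:Nash}, the terms with $|y-x|>R_\tau$ contribute less than any power of $1/\tau$. By Lemma~\ref{l:conc}, it is then enough to prove that
\begin{equation}\label{e:PP}
P_{0,\tau}(y,x)-P'_{0,\tau}(y,x)=O_*(\tau^{-1-\delta})\,.
\end{equation}

Take $\epsilon,\ell$ as in the last proof. Let $\mathcal C$ be the set of pairs $(r,e)$ with $r\in[\ell^2,\tau]$ and $e$ within distance $2R_\tau$ of $x$. We first compare the two environments on $\mathcal C$, using \eqref{e:local}. By \eqref{e:CS}, the gradient of the first term there is at most $C\ell^{-\vartheta}Y$ on $\mathcal C$, where
\[
Y:=\sup_z\frac{|\phi^\Lambda_{s,0}(z)|}{1+|z-x|/R_\tau}\,.
\]
Bounding $Y^q$ by a sum over $z$ for large $q$ and using \eqref{e:subgauss}, we see that $Y=O_*(L^{\epsilon'})$ for every fixed $\epsilon'>0$. The source in the second term of \eqref{e:local} is at distance at least $R_\tau-2$ from these edges. By \eqref{e:Nash}, the supremum of that term over $\mathcal C$ is $O_*(L^{-1})$. So by \eqref{e:V} the two environments satisfy
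\[
\sup_{\mathcal C}|a-a'|=O_*(L^{-\vartheta\eta/2})\,.
\]

Next, $P_{0,\tau}=P_{\ell^2,\tau}P_{0,\ell^2}$. Hence Lemma~\ref{l:holder}(a) and \eqref{e:Nash} give
\[
P_{0,\tau}(y,x)=\langle\rho_y^\ell,P_{\ell^2,\tau}\rho_x^\ell\rangle+O(L^{-2-\epsilon\vartheta})\,,
\]
and likewise for $P'$. Compare the two scalar products by \eqref{e:Duhamel}. By \eqref{e:energy}, the set $\mathcal C$ contributes $O_*(\ell^{-2}L^{-\vartheta\eta/2})=O_*(L^{-2-\epsilon/2})$. On the other edges, $P'_{\ell^2,r}\rho^\ell_x$ has $\ell^2$ norm smaller than any power of $1/L$. This proves \eqref{e:PP}.
\end{proof}

\begin{lem}\label{l:abar}
Let $a_\tau:=\frac1{4\tau}\sum_x|x|^2Q_\tau(x)$. There is $\bar a>0$ such that $|a_\tau-\bar a|\le C\tau^{-\delta}$ whenever $\tau$ is a power of two.
\end{lem}
\begin{proof}
Apply Lemma~\ref{l:kernel} with $\Lambda=\Z^2$ to both factors of $P_{0,2\tau}=P_{\tau,2\tau}P_{0,\tau}$. Using the deterministic bound \eqref{e:Nash} and taking expectations, we get $\|Q_{2\tau}-Q_\tau*Q_\tau\|_1\le C\tau^{-\delta}$. Both distributions have fourth moments $O(\tau^2)$, and $Q_\tau$ is centered. By the Cauchy--Schwarz inequality, $|a_{2\tau}-a_\tau|\le C\tau^{-\delta/2}$, which is summable over powers of two. The limit is positive since $Q_\tau\le C/\tau$.
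\end{proof}

\subsection{The Coupling}
Enlarge $[c_-,c_+]$, if necessary, so that it contains $\bar a$. Let $h^\Lambda_{s,t}$ solve \eqref{e:Langevin} for the potential $\bar at^2/2$, \emph{with the same noise}. For $k\ge0$ set
\[
\phi^k:=\phi^\Lambda_{-4^k,0}\,,\qquad h^k:=h^\Lambda_{-4^k,0}\,,\qquad\xi^k:=\phi^k-h^k\,.
\]
We first show that averages of $\xi^k$ at a scale slightly below $2^k$ are small.

\begin{lem}\label{l:average}
There is $\epsilon>0$ such that the following holds with $L:=2^k$ and $\ell:=L^{1-\epsilon}$. If $\dist(x,\Lambda^c)>\ell$, then $\langle\rho^\ell_x,\xi^k\rangle$ and $\langle\rho_x^\ell,\xi^{k+1}\rangle$ are $O_*(L^{-\epsilon})$.
\end{lem}
\begin{proof}
Fix $\delta<1$ for which Lemmas~\ref{l:kernel} and~\ref{l:abar} hold, and set $b:=\delta/4$ and $\epsilon:=b\vartheta/20$. Let $T\in\{4^k,4^{k+1}\}$, and let $\tau$ be a power of two with $\tau\asymp L^{2-2b}$. Then $\tau$ divides $T$, and $L\le\tau\le T\le\tau^2$. Let $P$ be the kernel of the reflected environment $V''(\nabla\phi^\Lambda_{-T,\cdot})$, let $\tilde\rho$ be the odd extension of $\rho^\ell_x$, and put
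\[
q_t:=P^*_{-t,0}\,\tilde\rho\,,\qquad\bar q_t:=\e^{\bar at\Delta}\tilde\rho\,,\qquad0\le t\le T\,.
\]
If $\Lambda=\Z^2$ there is no reflection. We claim that
\begin{equation}\label{e:qq}
q_t(y)-\bar q_t(y)=O_*(L^{-2-5\epsilon})\qquad\text{for all }t\le T,\ y\in\Z^2\,.
\end{equation}

Both functions are $O(\ell^{-2})$. Together with Lemma~\ref{l:holder}(c), this gives for all $y,y'$
\begin{equation}\label{e:qholder}
|q_t(y)-q_t(y')|+|\bar q_t(y)-\bar q_t(y')|\le CL^{-2+3\epsilon}\big(|y-y'|/L\big)^\vartheta\,.
\end{equation}
Fix $p\ge1$, and let $e_j$ be the supremum over $y$ of the $L^p(\bP)$ norm of $q_{j\tau}(y)-\bar q_{j\tau}(y)$. By oddness only $y\in\Lambda$ matters. Both functions vanish on the boundary of $\Lambda$. So if $\dist(y,\Lambda^c)<3R_\tau$, then by \eqref{e:qholder} they are at most $CL^{-2+3\epsilon-b\vartheta/2}$ at $y$. At all other $y\in\Lambda$ we use the identity
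\[
q_{(j+1)\tau}-\bar q_{(j+1)\tau}=Q_\tau*(q_{j\tau}-\bar q_{j\tau})+\big(P^*_{-(j+1)\tau,-j\tau}\,q_{j\tau}-Q_\tau*q_{j\tau}\big)+\big(Q_\tau*\bar q_{j\tau}-\e^{\bar a\tau\Delta}\bar q_{j\tau}\big)\,.
\]
The first term has norm at most $e_j$. The second is $O_*(\ell^{-2}\tau^{-\delta})$ by Lemma~\ref{l:kernel}. For the third, note that $\bar q_t$ is an average of translates of $\tilde\rho$. It therefore extends to a smooth function on $\R^2$ whose derivatives of order $i\le3$ are $O(\ell^{-2-i})$. The kernels $Q_\tau$ and $\e^{\bar a\tau\Delta}$ are centered, with covariance matrices $2a_\tau\tau I$ and $2\bar a\tau I$. By Taylor's formula and Lemma~\ref{l:abar}, the third term is $O(\tau^{1-\delta}\ell^{-4}+\tau^{3/2}\ell^{-5})$. There are $O(L^{2b})$ steps and $e_0=0$, so
\[
e_j\le C_pL^{-2+5\epsilon}\big(L^{-b\vartheta/2}+L^{2b-\delta}+L^{-\delta}+L^{-b}\big)\le C_pL^{-2-5\epsilon}\,.
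\]
During a time interval of length at most $\tau$, both functions change by at most $CL^{-2+3\epsilon-b\vartheta}$, by \eqref{e:qholder} and \eqref{e:Nash}. This proves \eqref{e:qq}.

Let $F:=\langle\rho_x^\ell,\phi^\Lambda_{-T,0}-h^\Lambda_{-T,0}\rangle$. On $\Lambda$, the functions $q_t$ and $\bar q_t$ solve Dirichlet problems with data $\rho^\ell_x$. They are thus non-negative there, and by \eqref{e:Nash} they are dominated by a deterministic function of $\ell^1$ norm at most $C$. By \eqref{e:derivative} and \eqref{e:qq},
\[
\|\mathsf DF\|^2\le2\int_0^T\sum_{y\in\Lambda}|q_t(y)-\bar q_t(y)|\,\big(q_t(y)+\bar q_t(y)\big)\dd t=O_*(L^{-5\epsilon})\,.
\]
Since $\E F=0$, the lemma follows from (G2).
\end{proof}

\begin{prop}\label{p:increments}
For all $k\ge0$ and $x\in\Lambda$ we have $\xi^{k+1}(x)-\xi^k(x)=O_*(2^{-2\delta k})$.
\end{prop}
\begin{proof}
Let $\zeta:=\xi^{k+1}-\xi^k$, and take $\epsilon,L,\ell$ from Lemma~\ref{l:average}. The difference $\phi^\Lambda_{-4^{k+1},t}-\phi^\Lambda_{-4^k,t}$ solves \eqref{e:linear} in $\Lambda$ for $t\in[-4^k,0]$, with initial data $O_*(\sqrt k)$. The same is true for $h$. By Lemma~\ref{l:holder}(b),
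\[
\zeta(x)-\zeta(x')=O_*(\sqrt k\,L^{-\epsilon\vartheta})\qquad\text{if }|x-x'|\le\ell\,.
\]
If $\dist(x,\Lambda^c)\le\ell$, take $x'$ on the boundary, where $\zeta$ vanishes. Otherwise average over $x'$ with the weights $\rho_x^\ell$ and use Lemma~\ref{l:average}.
\end{proof}

We now fix $\delta\in(0,1)$ as in the proposition, and define the \emph{bad events}
\[
\cB_j(x):=\big\{|\xi^j(x)-\xi^{j-1}(x)|>2^{-\delta j}\big\}\,,\qquad j\ge1\,.
\]
The event $\cB_j(x)$ depends only on the noise in $[-4^j,0]$. By Markov's inequality, $\bP(\cB_j(x))\le C_M2^{-Mj}$ for every $M$. Together with \eqref{e:subgauss} and H\"older's inequality, this gives the following. If $Y$ is a signed sum of at most three of the variables $\phi^i(x),h^i(x)$ with $i\le j$, then for every $\beta$,
\begin{equation}\label{e:bad}
\E\big(\e^{\beta|Y|};\ \cB_j(x)\big)\le C_\beta\,4^{-j}\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:coupling}]
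Set $g:=1/(2\pi\bar a)$. For $\Lambda=\Lambda_N$ use the noise
\[
B_0(y)-B_{-t}(y):=N^2\bar a^{-1/2}\,\cW\big([0,\bar at/N^2]\times N^{-1}(y+[0,1)^2)\big)\,,\qquad t\ge0\,.
\]
We have $h^k=\sqrt2\int_{-4^k}^0\e^{\bar a|t|\Delta_N}\dd B_t$. This converges almost surely to a field $h_N$ with covariance $(-\bar a\Delta_N)^{-1}$. By Proposition~\ref{p:increments}, $\xi^k$ also converges almost surely. So $\phi_N:=\lim_k\phi^k$ exists, and it has the required law.

Only finitely many of the events $\cB_j(x)$ occur. If none with $j>k$ occurs, then
\begin{equation}\label{e:good}
|\phi_N(x)-h_N(x)-\xi^k(x)|\le\epsilon_k:=\sum_{j>k}2^{-\delta j}\,.
\end{equation}
Applying this at the last bad index, we obtain
\[
\e^{\beta|\phi_N(x)-h_N(x)|}\le\e^{\beta\epsilon_0}\Big(\e^{\beta|\xi^0(x)|}+\sum_{j\ge1}\e^{\beta|\xi^j(x)|}1_{\cB_j(x)}\Big)\,,
\]
and \eqref{e:coupling} follows from \eqref{e:bad}.

Expand $\e^{t\Delta_N}$ and $p_t^D$ in sines and compare with \eqref{e:Xeps}. This shows that $N^{-2}\sum_x\psi(x/N)h_N(x)\to\sqrt g\langle X,\psi\rangle$ in $L^2$. It also shows that for $x\in D$ and $k=k(N)$,
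\begin{equation}\label{e:coarse}
(h_N-h^k)(\lfloor Nx\rfloor)\to\sqrt g\,X_\varepsilon(x)\ \text{ in }L^2\,,\qquad\text{if }\bar a4^k/N^2\to\varepsilon>0\,.
\end{equation}
It remains to treat $\phi_N-h_N$. By (G2), and since heat kernels contract $\ell^2$, the $L^2$ norm of $N^{-2}\sum_x\psi(x/N)\xi^k(x)$ is $O(2^k/N)$. That of $(\phi_N-h_N-\xi^k)(x)$ is $O(2^{-\delta k})$. Let $N\to\infty$ and then $k\to\infty$.
\end{proof}

\section{Truncated Moments of the Level Set Size}\label{s:Moments}\label{s:moments}
From now on we divide all lattice fields by $\sqrt g$, without changing the notation. The estimates above are unaffected, apart from a constant factor in $\epsilon_k$. For $1\le v\le m_N$ we abbreviate
\[
n:=\log N,\quad J:=\lfloor\log_2N\rfloor,\quad u:=m_N-v,\quad\mu:=\frac{m_N}n,\quad\kappa:=\frac un,\quad K_N:=K_N(v),\quad\pi_N:=\frac{K_N}{N^2}\,.
\]
Note that $0\le\kappa\le\mu\le2$. We will use the elementary bounds
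\begin{equation}\label{e:elementary}
\frac tn\log n\le1+\log^+t\,,\qquad\frac{\mu^2t}2\le2t-\frac{3t}{2n}\log n+C\,,\qquad0\le t\le n\,.
\end{equation}
The second, with $t=n$, shows that $K_N\ge cv$.

\subsection{The Coarse Fields}
Let $H_i:=h_N-h^i$. This Gaussian field depends only on the noise before time $-4^i$, and the fields $H_i-H_{i+1}$ are independent. Its covariance is
\[
\Cov\big(H_i(x),H_i(y)\big)=2\pi\int_{2\bar a4^i}^\infty\e^{t\Delta_N}(x,y)\,\dd t\,.
\]
Define $l=l(x)\ge1$ by $2^{J-l}\le\dist(x,\Lambda_N^c)<2^{J-l+1}$. For $c\le t\le4^{J-l}$, reflection and the local central limit theorem approximate $\e^{t\Delta_N}(x,y)$ by $(4\pi t)^{-1}\e^{-|x-y|^2/(4t)}$. For all $t$ its gradient is $O(t^{-3/2})$, which also bounds it by $C2^{J-l}t^{-3/2}$. This yields the following standard estimates, for $0\le i\le J-l$ and $|x-y|_\infty\le2^{J-l-1}$:
\begin{equation}\label{e:cov}
\Cov\big(H_i(x),H_i(y)\big)=\log\frac{2^{J-l}}{2^i\vee|x-y|}+O(1)\,,\qquad\E\big(H_i(x)-H_i(y)\big)^2\le C\frac{|x-y|}{2^i}\,.
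\end{equation}
For $i<J-l$ the variance of $(H_i-H_{i+1})(x)$ lies in $[c,C]$, and for all $x,y,i$,
\begin{equation}\label{e:decor}
0\le\Cov\big((H_i-H_{i+1})(x),(H_i-H_{i+1})(y)\big)\le C\e^{-c|x-y|/2^i}\,.
\end{equation}
Finally, locally uniformly in $x\in D$ (see \cite[Subsection~3.1]{BGL}),
\begin{equation}\label{e:green}
\Var h_N(\lfloor Nx\rfloor)=n+\log\rad(x)+c_0+o(1)\,.
\end{equation}

For a large constant $A\ge8$, set
\[
t_i:=n-i\log2\,,\quad S_i(x):=\mu t_i-H_i(x)\,,\quad d_i:=i\wedge(J-i)\,,\quad f_i:=A\log(2+d_i)\,.
\]
Given $\lambda\ge0$, we introduce a weak and a strong barrier event,
\begin{align*}
\cU_{j,j'}(x)&:=\{S_i(x)\ge-\lambda-Al(x)-f_i\text{ for }j\le i\le j'\}\,,\\
\cL_{j,j'}(x)&:=\{S_i(x)\ge f_i\text{ for }j\le i\le j'\}\,.
\end{align*}
The truncation event is $\cG_\lambda:=\bigcap_{x\in\Lambda_N}\cU_{0,J-l(x)}(x)$. It does not depend on $v$.

\begin{lem}\label{l:barrier}
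If $A$ is large enough, then $\bP(\cG_\lambda^c)\le C\e^{-c\lambda}$.
\end{lem}
\begin{proof}
The sites with $l(x)=l$ are covered by $C2^l$ squares of side $2^{J-l-1}$. On each square, by \eqref{e:cov}, Lemma~\ref{l:Acosta} applies to the rescaled bilinear interpolation of $H_i$, with $t=(J-l-i)\log2\le t_i$. By \eqref{e:elementary}, $2t-\frac34\log^+t\le\mu t_i+1$. Hence
\[
\bP(\cG_\lambda^c)\le C\sum_l\sum_i2^l\,\e^{-c(\lambda+Al+f_i)}\,,
\]
and the sums are bounded for large $A$.
\end{proof}

We fix such an $A$.

\subsection{First Moment}
Fix $x$ and $0\le j<j'\le J-l(x)$, and set
\[
T:=\Var\big(H_j(x)-H_{j'}(x)\big)\,,\qquad\alpha:=\lambda+Al(x)+f_j+f_{j'}\,.
\]
Given $H_{j'}(x)=z$, the density of $H_j(x)$ at $u+s$ equals
\begin{equation}\label{e:gauss}
\pi_N\,\frac nv\sqrt{\frac nT}\,\exp\Big(-\kappa s+\kappa z-\frac{\kappa^2(n-T)}2\Big)\exp\Big(-\frac{(s-z+\kappa(n-T))^2}{2T}\Big)\,.
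\end{equation}
Condition also on $H_j(x)=u+s$. By \eqref{e:cov}, $t_i-t_{j'}=\Var(H_i(x)-H_{j'}(x))+O(1)$. So, up to a bounded error, $S_{j'}(x),\dots,S_j(x)$ are samples of a Brownian bridge of duration $T$ with endpoints
\begin{equation}\label{e:ends}
a=\mu t_{j'}-z\,,\qquad b=v-s-\mu j\log2\,.
\end{equation}
Also $f_i\le f_j+f_{j'}+A\log(2+(i-j)\wedge(j'-i))$. Lemma~\ref{l:ballot} therefore bounds the conditional probability of $\cU_{j,j'}(x)$ from above, after both endpoints are raised by $\alpha$. It bounds that of $\cL_{j,j'}(x)$ from below, after both are lowered by $\alpha$. In particular, by \eqref{e:ballot1}, the density \eqref{e:gauss} restricted to $\cU_{j,j'}(x)$ is at most
\begin{equation}\label{e:density}
C\pi_N\Big(\frac nT\Big)^{3/2}\alpha^2(1+a^+)(1+s^-)\exp\Big(-\kappa s+\kappa z-\frac{\kappa^2(n-T)}2\Big)\,.
\end{equation}
These statements remain valid if the variances of the increments $(H_i-H_{i+1})(x)$ are increased by a bounded total amount. We will need this for the second moment.

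\begin{lem}\label{l:upper}
For all $1\le v\le m_N$, $x\in\Lambda_N$ and $s\in\R$,
\begin{equation}\label{e:upper}
\bP\big(\phi_N(x)-u\in[s,s+1],\ \cG_\lambda\big)\le C_\lambda\,\pi_N\,l(x)^3(1+s^-)\,\e^{-\kappa s}\,.
\end{equation}
If the event is intersected with $\bigcup_{j>k}\cB_j(x)$, the bound holds with an additional factor $2^{-k}$. This last statement also holds with $H_k(x)+\phi^k(x)$ in place of $\phi_N(x)$.
\end{lem}
\begin{proof}
Write $l=l(x)$. We claim that for all $j\ge0$,
\begin{equation}\label{e:upperH}
\bP\big(H_j(x)-u\in[s,s+1],\ \cU_{j,J-l}(x)\big)\le C_\lambda\,\pi_N\,(l+j)^3(1+s^-)\,\e^{-\kappa s}\,.
\end{equation}
If $l+j\le J/2$, use \eqref{e:density} with $j'=J-l$. Here $cn\le T\le n+C$, $\alpha\le C_\lambda(l+j)$ and $a\le Cl+|z|$, and $z$ is Gaussian with bounded variance. If $l+j>J/2$, drop the barrier. Since $\Var H_j(x)\le n+C$, the exponential Chebyshev inequality gives the bound $C\e^{-u^2/(2n)-\kappa s}\le Cn^{3/2}\pi_N\e^{-\kappa s}$, and $n\le C(l+j)$. This proves \eqref{e:upperH}.

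Let the variable $Y$ and the event $\cB$ depend only on the noise in $[-4^j,0]$. They are independent of $(H_i)_{i\ge j}$, so \eqref{e:upperH} gives
\begin{equation}\label{e:upperY}
\bP\big(H_j(x)+Y-u\in[s,s+1],\ \cB,\ \cG_\lambda\big)\le C_\lambda\,\pi_N\,(l+j)^3(1+s^-)\,\e^{-\kappa s}\,\E\big(\e^{3|Y|};\cB\big)\,.
\end{equation}
Let $j$ be the last index for which $\cB_j(x)$ occurs, with $j=0$ if there is none. By \eqref{e:good}, $\phi_N(x)$ is within $\epsilon_0$ of $H_j(x)+\phi^j(x)$. Summing \eqref{e:upperY} over $j$ with $Y=\phi^j(x)$ and using \eqref{e:bad} proves the first two claims. For the third, sum over $j>k$ with $Y=(h^j-h^k+\phi^k)(x)$ and $\cB=\cB_j(x)$.
\end{proof}

For the rest of this section, $v=v_N$ and $\gamma$ are as in Theorem~\ref{t:main}. We work along a subsequence on which $2^J/N$ converges. Fix $\lambda$, $k$, a bounded interval $I$ and a non-negative $\psi\in C_c(D)$; constants may depend on all of them. Let $r$ be a large integer, which will tend to infinity after $N$. We write $o_r(1)$ for deterministic quantities which vanish as $r\to\infty$, and $o_\bP(1)$ for quantities which tend to zero in probability as $N\to\infty$ with $r$ fixed.

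Let $\cF$ be generated by the noise before time $-4^{J-r}$, and set $\varepsilon:=\lim_N\bar a4^{J-r}/N^2\asymp4^{-r}$. Let $\chi_x$ be the indicator of $\{H_k(x)+\phi^k(x)-u\in I\}$, and define
\[
\chi_x^+:=\chi_x1_{\cU_{k,J-r}(x)}\,,\qquad\chi_x^-:=\chi_x1_{\cL_{k,J-r}(x)}\,,\qquad\cN^\pm:=\frac1{K_N}\sum_x\psi(x/N)\,\chi^\pm_x\,.
\]
Denote by $\phi^k_\infty$ and $h^k_\infty$ the variables $\phi^k(0)$ and $h^k(0)$ for $\Lambda=\Z^2$, and put
\begin{equation}\label{e:ck}
c^{(k)}(\gamma):=\e^{c_0\gamma^2/2}\,\frac{\E\e^{\gamma\phi^k_\infty}}{\E\e^{\gamma h^k_\infty}}\,,\qquad\cI:=c^{(k)}(\gamma)\,\langle Z_\gamma,\psi\rangle\int_I\e^{-\gamma s}\dd s\,.
\end{equation}

\begin{lem}\label{l:first}
There are random variables $\cI_r^\pm\ge0$, which tend to $\cI$ in probability as $r\to\infty$, such that
\[
\cI_r^--o_\bP(1)\le\E(\cN^-\,|\,\cF)\le\E(\cN^+\,|\,\cF)\le\cI_r^++o_\bP(1)\,.
\]
\end{lem}
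\begin{proof}
For a site $x_N$ with $\psi(x_N/N)>0$, let
\[
\Phi^\pm_N(x_N,z,w):=\pi_N^{-1}\,\E\big(\chi^\pm_{x_N}\,\big|\,H_{J-r}(x_N)=z,\ \phi^k(x_N)=w\big)\,.
\]
To compute it, take $j=k$ and $j'=J-r$ in \eqref{e:gauss}, multiply by the probability of the barrier event, and integrate over $s\in I-w$. By \eqref{e:density},
\begin{equation}\label{e:dominate}
\Phi^\pm_N(x_N,z,w)\le C_r\,\e^{3|z|+3|w|}\,.
\end{equation}

Now let $N\to\infty$, with $x_N/N\to x$ and with $z,w$ convergent. Then $\kappa\to\gamma$ and $v/n\to2-\gamma$. By \eqref{e:green} and \eqref{e:coarse},
\[
T-n\to\log\rad(x)+c_0-\Var h^k_\infty-\sigma_\varepsilon^2(x)\,.
\]
In particular the last factor in \eqref{e:gauss} tends to one. In \eqref{e:ends} we have $b\to\infty$, $b/v\to1$ and $a=2\sigma_\varepsilon^2(x)-z+O(1)$, while $\alpha=O(\log r)$. For $a'>0$,
\[
\frac nv\big(1-\e^{-2a'(b\pm\alpha)/T}\big)\longrightarrow\Theta(a'):=\begin{cases}\big(1-\e^{-2(2-\gamma)a'}\big)/(2-\gamma)\,,&\gamma<2\,,\\ 2a'\,,&\gamma=2\,.\end{cases}
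\]
The function $\Theta$ is increasing and concave, and vanishes at zero. So changing $a'\ge\log^2r$ by $O(\log r)$ changes $\Theta(a')$ by a factor $1+o_r(1)$. We now apply \eqref{e:ballot2}, and use monotonicity in $a$ when $a$ is small. It follows that all limit points of $\Phi^\pm_N$ lie between the two values
\begin{equation}\label{e:limitpoints}
\big(\e^{c_0}\rad(x)\big)^{\gamma^2/2}\,\frac{\e^{\gamma w}}{\E\e^{\gamma h^k_\infty}}\,\e^{\gamma z-\gamma^2\sigma^2_\varepsilon(x)/2}\,\Theta^\pm\big(2\sigma_\varepsilon^2(x)-z\big)\int_I\e^{-\gamma s}\dd s\,,
\end{equation}
where
\[
\Theta^-(a):=(1-o_r(1))\,\Theta(a)1_{\{a\ge\log^2r\}}\,,\qquad\Theta^+(a):=(1+o_r(1))\,\Theta(a\vee\log^2r)\,.
\]
The variable $\phi^k(x_N)$ is independent of $\cF$, and converges in law to $\phi^k_\infty$ by \eqref{e:local2}. Also $H_{J-r}(\lfloor Nx\rfloor)\to X_\varepsilon(x)$ by \eqref{e:coarse}. Both have bounded exponential moments, so \eqref{e:dominate} gives uniform integrability. The stated inequalities follow, with
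\[
\cI^\pm_r:=c^{(k)}(\gamma)\int_I\e^{-\gamma s}\dd s\int_D\psi\,\rad^{\gamma^2/2}\,\e^{\gamma X_\varepsilon-\gamma^2\sigma_\varepsilon^2/2}\,\Theta^\pm(2\sigma_\varepsilon^2-X_\varepsilon)\,\dd x\,.
\]

It remains to let $r\to\infty$. On the support of $\psi$ we have $\sigma_\varepsilon^2\asymp r$. Suppose $\gamma<2$. Then $\Theta^\pm$ is bounded, and tends to $1/(2-\gamma)$ uniformly on $[\log^2r,\infty)$. By Gaussian tilting, the region $\{2\sigma_\varepsilon^2-X_\varepsilon<\log^2r\}$ contributes $O(\e^{-cr})$ in expectation. So $\cI_r^\pm\to\cI$ by \eqref{e:GMC}.

Suppose $\gamma=2$. By Lemma~\ref{l:Acosta}, $2\sigma_\varepsilon^2-X_\varepsilon\ge0$ on the support of $\psi$ with probability tending to one. For $a\ge0$ we have $|\Theta^\pm(a)-2a|\le o_r(1)a+C\log^2r$. As recalled after \eqref{e:GMC}, $\int\psi\,\e^{2X_\varepsilon-2\sigma_\varepsilon^2}\dd x$ is of order $r^{-1/2}$ in probability. So again $\cI_r^\pm\to\cI$.
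\end{proof}

\subsection{Second Moment}
\begin{lem}\label{l:second}
There are $\mathcal R_N\ge0$ with $\limsup_N\E\mathcal R_N\le Cr^{-2}$, such that
\[
\E\big((\cN^-)^2\,\big|\,\cF\big)\le(1+o_r(1))(\cI_r^+)^2+o_\bP(1)+\mathcal R_N\,.
\]
\end{lem}
\begin{proof}
We begin with a decoupling bound. Consider a centered Gaussian pair with correlation $\varrho\in[0,1)$. Its density is at most $\sqrt{(1+\varrho)/(1-\varrho)}$ times that of an independent pair whose variances are multiplied by $1+\varrho$. Apply this to the increments $H_m-H_{m+1}$, $k\le m<i$, at two sites with $|x-y|\ge M2^i$. By \eqref{e:decor}, the correlations sum to $O(\e^{-cM})$. So if $M$ is at least a large constant $M_0$, we may treat the increments at $x$ as independent of those at $y$. The price is a factor $1+O(\e^{-cM})$ and a total increase $O(\e^{-cM})$ in the variances. We call the resulting walks \emph{decoupled}.

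We split the pairs $(x,y)$ in $(\cN^-)^2$ into three classes.

\smallskip\noindent\emph{Far pairs: $|x-y|\ge r2^{J-r}$.} Decouple with $i=J-r$ and $M=r$. The decoupled walks satisfy \eqref{e:dominate}. Since $T$ changes by $o_r(1)$, they also satisfy the upper bound in \eqref{e:limitpoints}, up to a factor $1+o_r(1)$. By \eqref{e:local2}, applied to $\Lambda_N$ and to disjoint balls around $x$ and $y$, the pair $(\phi^k(x),\phi^k(y))$ converges in law to two independent copies of $\phi_\infty^k$. As in the last proof, these pairs therefore contribute at most $(1+o_r(1))(\cI_r^+)^2+o_\bP(1)$. We let $\mathcal R_N$ be the contribution of all other pairs.

\smallskip
For these we use one consequence of \eqref{e:density}. Take $j=k$ and $j'=J-r$, so that $\alpha=O(\log r)$ and $a\le Cr+|z|$. Both $n-T$ and the variance of $z=H_{J-r}(x)$ equal $r\log2+O(1)$. Integrating over $z$ gives
\begin{equation}\label{e:xfactor}
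\E\big(\chi_x^-\,\big|\,\phi^k(x)=w\big)\le Cr^2\,\pi_N\,\e^{3|w|}\,,
\end{equation}
and the same holds for a decoupled walk.

\smallskip\noindent\emph{Near pairs: $|x-y|<M_02^r$.} Bounding $\chi_y^-$ by one, their expected contribution is at most $C_r/K_N$. This tends to zero because $v_N\to\infty$.

\smallskip\noindent\emph{Remaining pairs.} Let $i\in[r,J-r]$ be maximal with $M_02^i\le|x-y|$. Since $d_i\ge r$, for given $x$ and $i$ there are at most $Cd_i^24^i$ such sites $y$. Condition on the noise before time $-4^i$ and on $(\phi^k(x),\phi^k(y))=(w,w')$, and decouple the increments below $i$.

If $\chi_y^-=1$, then $H_i(y)=\mu t_i-a$ with $a\ge f_i$. We bound the probability that the decoupled walk at $y$ fulfils the rest of its requirements, taking $j=k$ and $j'=i$. Here $T\asymp i$ and $n-T=t_i+O(1)$. If $\kappa\ge1$ we use \eqref{e:density}, where $\alpha\le Ca$. If $\kappa<1$, then $n/v\le C$, and we use \eqref{e:gauss} with no barrier. Since $\kappa\mu-\kappa^2/2=\mu^2/2-(\mu-\kappa)^2/2$, the probability is at most
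\[
C\,\e^{3|w'|}\,\pi_N\Big(\frac ni\Big)^{3/2}\e^{\mu^2t_i/2}\times\begin{cases}\sup_{a\ge f_i}a^3\e^{-a}\,,&\kappa\ge1\,,\\ \e^{-(\mu-1)^2t_i/2}\,,&\kappa<1\,.\end{cases}
\]
In both cases the last factor is at most $Cd_i^{-7}$, because $A\ge8$ and $t_i\ge d_i\log2$. By \eqref{e:elementary},
\[
\Big(\frac ni\Big)^{3/2}\e^{\mu^2t_i/2}\le C\,\e^{2t_i}\Big(\frac{n^{(i\log2)/n}}i\Big)^{3/2}\le CN^24^{-i}\,.
\]
The walk at $y$ thus contributes at most $C\e^{3|w'|}K_N4^{-i}d_i^{-7}$. The remaining factor, which belongs to $x$, is bounded by \eqref{e:xfactor}. After integrating over $w,w'$ and summing over $y$, $x$ and $i$, the expected contribution of these pairs is at most
\[
CK_N^{-2}\sum_{i=r}^{J-r}N^2\cdot r^2\pi_N\cdot d_i^24^i\cdot K_N4^{-i}d_i^{-7}\le Cr^{-2}\,.\qedhere
\]
\end{proof}

\section{Proofs of the Level Set Theorems}\label{s:proofs}
\subsection{Structure of Level Sets}
We first identify the constant in Theorem~\ref{t:main}.

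\begin{lem}\label{l:cV}
The limit $c_V(\gamma):=\lim_kc^{(k)}(\gamma)$ exists and lies in $(0,\infty)$.
\end{lem}
\begin{proof}
The variable $Y:=h^{k+1}_\infty-h^k_\infty$ is independent of $(\phi^k_\infty,h^k_\infty)$. Outside $\cB_{k+1}(0)$ we have $\phi^{k+1}_\infty=\phi^k_\infty+Y+O(2^{-\delta k})$. So by \eqref{e:bad},
\[
\E\e^{\gamma\phi^{k+1}_\infty}=\big(1+O(2^{-\delta k})\big)\,\E\e^{\gamma\phi^k_\infty}\,\E\e^{\gamma Y}+O(4^{-k})\,.
\]
Both expectations on the right are at least one, by Jensen's inequality. Also $\E\e^{\gamma h_\infty^{k+1}}=\E\e^{\gamma h^k_\infty}\,\E\e^{\gamma Y}$. Hence $c^{(k+1)}(\gamma)/c^{(k)}(\gamma)=1+O(2^{-\delta k})$, and the product of these ratios converges to a positive limit.
\end{proof}

If $V$ is quadratic, then $\bar a=V''$ and $\phi^k=h^k$, so $c_V(\gamma)=\e^{c_0\gamma^2/2}$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
It suffices to argue along subsequences on which $2^J/N$ converges. Fix $\psi$ and $I$ as in Section~\ref{s:moments}, and set
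\[
\cN^k(I):=\frac1{K_N}\sum_x\psi(x/N)\,\chi_x\,,\qquad\cN(I):=\frac1{K_N}\sum_x\psi(x/N)\,1_{\{\phi_N(x)-u_N\in I\}}\,.
\]
Let $N\to\infty$ and then $r\to\infty$. By Lemmas~\ref{l:first} and~\ref{l:second}, we have in probability
\[
\E(\cN^-\,|\,\cF)\to\cI\,,\qquad\Var(\cN^-\,|\,\cF)\to0\,,\qquad\E(\cN^+-\cN^-\,|\,\cF)\to0\,.
\]
By the conditional Chebyshev and Markov inequalities, both $\cN^-$ and $\cN^+$ tend to $\cI$. On $\cG_\lambda$ we have $\cN^k(I)=\cN^+$. Letting $\lambda\to\infty$ and using Lemma~\ref{l:barrier}, we conclude that for every $k$,
\begin{equation}\label{e:klimit}
\cN^k(I)\ \overset{\bP}{\longrightarrow}\ c^{(k)}(\gamma)\,\langle Z_\gamma,\psi\rangle\int_I\e^{-\gamma s}\dd s\qquad\text{as }N\to\infty\,.
\end{equation}

Let $I_k^+$ and $I_k^-$ be the interval $I$, respectively enlarged and shrunk by $\epsilon_k$ at each end. By \eqref{e:good},
\[
\cN^k(I_k^-)-\mathcal E\le\cN(I)\le\cN^k(I_k^+)+\mathcal E\,,
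\]
where $\mathcal E$ is the contribution to $\cN(I)+\cN^k(I)$ of the sites at which some $\cB_j(x)$ with $j>k$ occurs. By Lemma~\ref{l:upper}, $\E(\mathcal E;\cG_\lambda)\le C_\lambda2^{-k}$, with $C_\lambda$ independent of $k$. Let $N$, $k$ and $\lambda$ tend to infinity in this order. By \eqref{e:klimit} and Lemma~\ref{l:cV}, we obtain \eqref{e:main} for the test function $\psi\otimes1_I$. This implies vague convergence on $D\times\R$.

There are at most $C2^{-l}N^2$ sites with $l(x)=l$. So by \eqref{e:upper}, the expected mass on $\cG_\lambda$ that the left side of \eqref{e:main} gives to sites with $l(x)\ge l_0$ and heights in $[s,s+1]$ is at most
\begin{equation}\label{e:tight}
C_\lambda\,l_0^3\,2^{-l_0}(1+s^-)\,\e^{-\kappa s}\,.
\end{equation}
Thus no mass escapes to $\partial D$. If $\gamma>0$, none escapes to $s=+\infty$ either.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:extreme}]
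Uniformly in $1\le v\le\log n$ we have $K_N(v)\sim v\e^{2v}/\sqrt{2\pi}$. If \eqref{e:extreme} failed, there would be a subsequence and $v_N\to\infty$ with $v_N\le\log n$, along which the probability stays bounded below. This contradicts Theorem~\ref{t:main} with $\gamma=2$.

Since $Z>0$, \eqref{e:extreme} shows that $\max\phi_N-m_N$ is tight from below. The bound \eqref{e:tight} holds for all $1\le v\le m_N$. Taking $v=1$ and summing over large $s$ gives tightness from above.
\end{proof}

\subsection{Distance to the Second Maximum}
Let $x^*$ be the maximizer of $\phi_N$ in $\Lambda_N$, and let $E_N$ be the event $\{\dist(x^*,\Lambda_N^c)\ge3\}$.

\begin{lem}\label{l:shape}
We have $\bP(E_N)\to1$. Moreover, the differences $\phi_N(x^*)-\phi_N(z)$, for $z$ within graph distance two of $x^*$, are tight.
\end{lem}
\begin{proof}
The first claim follows from the tightness of the maximum and \eqref{e:tight} with $v=1$. The same two facts show that $\Sigma:=\sum_{x\in\Lambda_N}\e^{3(\phi_N(x)-m_N)}$ is tight.

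Let $\mathcal A$ be the set of even sites or the set of odd sites of $\Lambda_N$, and condition on the field outside $\mathcal A$. For $x\in\mathcal A$, let $\nu_x$ be the mode of the conditional density of $\phi_N(x)$. The second derivative of the logarithm of this density lies between two negative constants. So $\phi_N(x)-\nu_x$ has uniform Gaussian tails, and is non-negative with conditional probability at least $c$.

Set $\Sigma':=\sum_{x\in\mathcal A}\e^{3(\nu_x-m_N)}$. The part of this sum which comes from sites with $\phi_N(x)\ge\nu_x$ is at most $\Sigma\wedge\Sigma'$, and has conditional mean at least $c\Sigma'$. Hence $\Sigma\ge c\Sigma'/2$ with conditional probability at least $c/2$, and $\Sigma'$ is tight as well. The conditional probability that some $x\in\mathcal A\cap\Gamma_N(v)$ has $\phi_N(x)-\nu_x>R$ is at most $C\e^{3v}\e^{-cR^2}\Sigma'$. Therefore, for fixed $v$ and large $R$, with probability close to one all $x\in\Gamma_N(v)$ satisfy $\nu_x\ge m_N-v-R$.

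By \eqref{e:V}, the equation for the mode expresses $\nu_x$ as a convex combination of the four neighboring values, with weights at least $c_-/(4c_+)$. So if also $\max\phi_N\le m_N+v$, all neighbors of $\Gamma_N(v)$ have height at least $m_N-C(v+R)$. Applying this argument twice, starting from $x^*$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gap}]
We return to the original normalization of $\phi_N$, and write $\omega_z:=\phi_N(x^*)-\phi_N(z)$. Adding $w$ to the value at $x$ preserves Lebesgue measure, and maps $\{x^*=x\}$ onto $\{x^*=x,\ \gap_N>w\}$. Therefore
\begin{equation}\label{e:gapidentity}
\bP(\gap_N>w,\ E_N)=\E\Big(\prod_{y\sim x^*}\e^{V(\omega_y)-V(\omega_y+w)};\ E_N\Big)\,.
\end{equation}

On $E_N$, condition on $x^*$ and on the field at all sites other than its four neighbors. No two of these neighbors are adjacent. So the variables $\omega_y$, $y\sim x^*$, are conditionally independent, with densities $p_y$ on $[0,\infty)$ proportional to $\e^{-U_y}$, where
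\[
U_y(t):=V(t)+\sum_{z\sim y,\ z\ne x^*}V(t-\omega_z)\,.
\]
We have $4c_-\le U_y''\le4c_+$. Since all $\omega_z\ge0$, the minimizer $t_y$ of $U_y$ lies in $[0,\max_z\omega_z]$, where $z$ runs over the same three sites. It follows that
\begin{equation}\label{e:py}
c\,\e^{-2c_+(t-t_y)^2}\le p_y(t)\le C\,\e^{-2c_-(t-t_y)^2}\,,\qquad|p_y'(t)|\le C\,,\qquad t\ge0\,.
\end{equation}

For $t\ge0$, the quantity $V(t+w)-V(t)-V(w)$ equals $tV'(w)+O(t^2)$ and is at least $c_-tw$. Also $c_-w\le V'(w)\le c_+w$. Hence for $w\ge1$,
\[
\Big|\e^{V(w)}\int_0^\infty p_y(t)\,\e^{V(t)-V(t+w)}\dd t-\frac{p_y(0)}{V'(w)}\Big|\le C\int_0^\infty(t+t^2)\,\e^{-c_-tw}\dd t\le\frac C{w^2}\,.
\]
Inserting this in \eqref{e:gapidentity}, we obtain uniformly in $N$
\[
V'(w)^4\,\e^{4V(w)}\,\bP(\gap_N>w,\ E_N)=G_N+O(1/w)\,,\qquad G_N:=\E\Big(\prod_{y\sim x^*}p_y(0);\ E_N\Big)\,.
\]
By \eqref{e:py}, $G_N\le C$. By \eqref{e:py} and Lemma~\ref{l:shape}, $\liminf_NG_N>0$. Since $\bP(E_N)\to1$, the first claim follows.

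Finally, $\prod_yp_y(0)$ is a bounded continuous function of the $\omega_z$ with $z$ at graph distance two from $x^*$. For the DGFF these variables converge jointly in law, by the convergence of the full extremal process \cite[Theorem~2.1]{BLfull}. In that case $G_N$ converges.
\end{proof}

\end{document}
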